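\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\def\GL{\mathrm{GL}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Qbar{\overline{\mathbb Q}}
\def\mcal{\mathcal}
\def\eps{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\adj}{adj}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Lines of binary quartic forms, and an asymptotic formula for the average number of integral points on elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the total number of integral points on the elliptic curves $y^2=x^3+ax+b$ of height less than~$T$ is asymptotic to~$cT^{3/4}$, with an explicit constant~$c>0$ and a power saving error term. The average number of integral points is therefore asymptotic to a constant multiple of~$T^{-1/12}$. The result is unconditional, and the size of the points is not restricted. Mordell's descent turns an integral point into a solution of a quartic Thue equation. We cover the binary quartic forms by segments along which one real root is almost constant, and show by means of an auxiliary polynomial that few forms on each segment have a large solution.
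\end{abstract}

\tableofcontents

\section{Introduction}\label{section:1}
This article determines the asymptotic size of the average number of integral points on the curves
\begin{align}
Y_{a,b}\colon y^2=x^3+ax+b,\qquad a,b\in\Z,\qquad 4a^3+27b^2\neq0 .
\end{align}
We keep the conventions of Kim~\cite{Kim}. Thus $(x,y)$ and $(x,-y)$ are counted once, and the curves are ordered by
\begin{align}
H(Y_{a,b})=\max\left\{2^{12}3^4|a|^3,\ 2^{14}3^{12}b^2\right\}.
\end{align}
Let $N(T)$ be the total number of integral points on the curves of height less than~$T$. Our main result, Theorem~\ref{theorem:main}, is the formula
\begin{align}\label{eq:main}
N(T)=c\,T^{3/4}+O_\eps\left(T^{3/4-1/6000+\eps}\right),
\end{align}
where
\begin{align}\label{eq:c}
c=\int_{|a|<2^{-4}3^{-4/3}}\int_{|b|<2^{-7}3^{-6}}\int_{x^3+ax+b>0}\frac{dx\,db\,da}{2\sqrt{x^3+ax+b}} .
\end{align}
The number of curves has order~$T^{5/6}$, so the average number of integral points is asymptotic to a constant multiple of~$T^{-1/12}$. The number of curves having an integral point also satisfies~\eqref{eq:main}, and almost all of these curves have exactly one.

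Kim proved that $N(T)\ll T^{5/6}$, with the bound $2.1\times10^8$ for the average. Alp\"oge~\cite{Alpoge} obtained the bound~$66$ for the family of minimal curves, and Alp\"oge and Ho~\cite{AH} bounded the moments of order up to~$\log_25$. Both of the latter papers record the expectation that the average is zero, which~\eqref{eq:main} confirms for every subfamily of positive density. For families of quadratic twists, savings of a power of a logarithm are due to Chan~\cite{Chan} and to Browning and Chan~\cite{BC}.

The main term of~\eqref{eq:main} is a volume, and comes from points with $x$ of size about~$T^{1/6}$. The difficulty lies in the large points, for the only available bound on~$x$ is Baker's, which is exponential in a power of~$T$. The same difficulty appears in related problems. Chan and Koymans~\cite{CK} count elliptic curves by discriminant, either assuming the $abc$ conjecture or restricting the invariant~$c_4$ to a polynomial range. Faye~\cite{Faye} counts Thue equations having a solution in a polynomial range.

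We now describe the method. Put $X=T^{1/6}$. By the construction of Mordell~\cite{Mordell}, in the form given in~\cite{Kim}, an integral point yields a binary quartic form~$f$ with a solution of $f(m,n)=1$. After reduction there are about $X^5$ forms, and the earlier argument allows each of them a bounded number of solutions. We have to show that $o(X^{9/2})$ of them have a large solution. For such a solution, $m/n$ is very close to a real root~$\alpha$ of~$f$. We choose a small form~$g$ which almost vanishes at~$\alpha$, so that the root hardly moves along the segment $f+\lambda g$, $|\lambda|\le\ell$. This allows us to construct a polynomial in $\lambda,m,n$ which vanishes at all solutions of a given size on the segment. The construction is in the spirit of the determinant method of Bombieri and Pila~\cite{BP}, and especially of Heath-Brown's version for points near a variety~\cite{HB}; see also~\cite{Reuss}.

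If the solutions are bounded by a power of~$X$, the polynomial has bounded degree, and the solutions lie on a bounded number of curves. For most segments these curves have degree at least four over the $\lambda$-line, so they carry at most about $\ell^{1/4}$ solutions. We are able to take $\ell$ close to~$X^{0.668}$, and the saving $\ell^{3/4}$ is then just larger than~$X^{1/2}$. For larger solutions the degree is unbounded. In that range we differentiate the polynomial along a connection with finite monodromy, and conclude with a Wronskian. This step follows the pattern of the theory of $G$-functions~\cite{Bombieri} and of Shidlovskii's lemma~\cite{Shidlovskii}, although we use no theorem from there.

The paper is arranged as follows. Section~\ref{section:2} passes from integral points to reduced quartic forms. Section~\ref{section:3} constructs the auxiliary polynomial. Sections~\ref{section:4} and~\ref{section:5} count the solutions on one segment in the two ranges. Section~\ref{section:6} covers the forms by segments, and Section~\ref{section:7} computes the main term and completes the proof.

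Two limitations should be mentioned. We do not expect the exponent $1/6000$ to be optimal. Also, we use approximation at the real place only, so the question on $S$-integral points raised in~\cite{Kim} is not treated here.

Throughout, $X$ is large, and $\eps>0$ is arbitrarily small. The letter~$C$ denotes an absolute constant which may change from one occurrence to the next. Implied constants depend at most on~$\eps$.

\section{Quartic forms associated to a large integral point}\label{section:2}
In this section we replace large integral points by solutions of reduced Thue equations. We need two known theorems.

\begin{theorem}[Baker \cite{Baker}]\label{theorem:baker}
An integral point on $Y_{a,b}$ satisfies $\log(1+|x|)\ll\max(|a|,|b|)^C$.
\end{theorem}

\begin{theorem}[Evertse {\cite[Corollary 2]{Evertse}}]\label{theorem:evertse}
If $f$ is an integral binary quartic form with non-zero discriminant, then the number of integer solutions of $f(m,n)=1$ is bounded by an absolute constant.
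\end{theorem}

Fix a sufficiently large absolute constant~$C_0$. Let $\mcal P(X)$ be the set of quadruples $(a,b,x,y)$ such that $(x,y)\in Y_{a,b}(\Z)$ and
\begin{align}
|a|\le X^2,\qquad |b|\le X^3,\qquad x>C_0X^4,\qquad y>0 .
\end{align}
We call such a point \emph{primitive} if there is no prime $p$ with $p^2\mid x$, $p^3\mid y$ and $p^4\mid a$. As in~\cite{Kim}, we attach to a point the form
\begin{align}\label{eq:Q}
Q(u,v)=u^4-6xu^2v^2-8yuv^3-(3x^2+4a)v^4 .
\end{align}
Its usual invariants are $I=-48a$ and $J=-1728b$, and its discriminant is $-2^{12}(4a^3+27b^2)$.

\begin{lemma}\label{lemma:irreducible}
For a point of $\mcal P(X)$, the form $Q$ is irreducible over~$\Q$ and has a real root.
\end{lemma}
\begin{proof}
Put $s=\sqrt x$. Then $y=s^3+a/(2s)+O(X^3/s^3)$, and hence
\[
Q(\zeta-s,1)=\zeta^3(\zeta-4s)-4a\zeta/s+O\left(X^3(|\zeta|+s)/s^3\right).
\]
By Rouch\'e's theorem, three roots of $Q(u,1)$ lie within $O(X/s)$ of~$-s$. The fourth is close to $3s$, and is therefore real. If $Q$ were reducible, some monic integral factor would have all its roots near~$-s$. If this factor had degree two or three, its discriminant would be a non-zero integer of absolute value less than one. If it were linear, the derivative of $Q(u,1)$ at its root would be a non-zero integer of size $O(X^2/s)$. Both are impossible when $C_0$ is large.
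\end{proof}

Let $t\ge1$. For a binary form $h$ of degree~$d$, let $\|h\|$ be the largest absolute value of a coefficient of $h(tu,v/t)$. In these coordinates the integral forms are a lattice of covolume one. A non-zero integral form has $\|h\|\ge t^{-d}$, and $\|h\|\ge t^d$ if $h(1,0)\ne0$. If $Z\gg t^d$, a cube of side~$Z$ contains $O(Z^{d+1})$ integral forms. The next lemma is standard reduction theory; compare~\cite{BS}.

\begin{lemma}\label{lemma:reduction}
For each point of $\mcal P(X)$ there is a power of two~$t$, with $1\le t\ll X^{1/4}$, such that at least $t^2$ forms $f$ in the $\GL_2(\Z)$-orbit of~$Q$ satisfy $\|f\|\ll X$.
\end{lemma}
\begin{proof}
Since $Q$ has a simple real root, a real substitution of determinant $\pm1$ takes it to the shape $v(u^3+puv^2+qv^3)$. The invariants give $p=16a$ and $q=64b$. After a further diagonal substitution we obtain $\gamma_0$, of determinant $\pm1$, with
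\[
Q\circ\gamma_0=Xu^3v+16aX^{-1}uv^3+64bX^{-2}v^4 .
\]
Write $\gamma_0=\gamma_1\,\mathrm{diag}(t,t^{-1})\,\gamma_2$, where $\gamma_1\in\GL_2(\Z)$, $t\ge1$ is a power of two, and $\gamma_2$ lies in a fixed compact subset of $\GL_2(\R)$. Then $f=Q\circ\gamma_1$ has $\|f\|\ll X$. As $f(1,0)\neq0$, we have $t^4\ll X$, and the forms $f(u+jv,v)$ with $0\le j<t^2$ are distinct. They all have norm $O(X)$.
\end{proof}

For a given $t$, a \emph{solution} will mean a triple $(f,m,n)$ with $\|f\|\ll X$ which is $\GL_2(\Z)$-equivalent to $(Q,1,0)$ for some primitive point of $\mcal P(X)$. In particular $f(m,n)=1$. A solution determines its point, since the invariants of~$f$ give $a$ and~$b$, and the Hessian $f_{uu}f_{vv}-f_{uv}^2$ takes the value $-144x$ at $(m,n)$.

We use one of two charts. If $|m/t|\le|tn|$, we put $h^*(u,v)=h(tu,v/t)$ for every form~$h$, and $(w_1,w_2)=(m/t,tn)$. Otherwise we put $h^*(u,v)=h(tv,u/t)$ and $(w_1,w_2)=(tn,m/t)$. In both cases $f^*(w_1,w_2)=1$. We write $\varphi(z)=f^*(z,1)$, and call $R=|w_2|$ the \emph{size} of the solution.

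\begin{lemma}\label{lemma:root}
We have $R\gg X^{1/2}$ and $\log R\ll X^C$. There is a real root $\alpha\in[-2,2]$ of~$\varphi$ such that
\[
|w_1/w_2-\alpha|\ll R^{-4}|\varphi'(\alpha)|^{-1},\qquad X^{-2}\ll|\varphi'(\alpha)|\ll X .
\]
\end{lemma}
\begin{proof}
Put $z=w_1/w_2$, so that $|z|\le1$ and $\varphi(z)=R^{-4}$. The formula for the Hessian reads $144x=9R^4\varphi'(z)^2-12\varphi''(z)$. Hence $x\asymp R^4\varphi'(z)^2$, and so $R^4\gg X^2$. Moreover $X|\varphi(z)|/\varphi'(z)^2\ll X/x\ll X^{-3}$. Newton's method therefore gives a real root $\alpha$ with $|z-\alpha|\ll R^{-4}/|\varphi'(z)|$ and $\varphi'(\alpha)\asymp\varphi'(z)$. Removing the factor $u-\alpha v$ from~$f^*$, we find that
\begin{align}\label{eq:disc}
1\le|\Disc f|\ll X^4\varphi'(\alpha)^2 .
\end{align}
Thus $R^4\ll xX^4$, and Theorem~\ref{theorem:baker} bounds $\log R$.
\end{proof}

We call $\alpha$ the \emph{root} of the solution. We divide the solutions into $O(\log^2X)$ classes, according to~$t$, the chart, and the power of two $\rho\ll1$ for which $X\rho<|\varphi'(\alpha)|\le2X\rho$. From now on we fix a class~$\mcal S$. By Lemma~\ref{lemma:reduction}, our task is to prove that
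\begin{align}\label{eq:goal}
\#\mcal S\ll X^{4.499+\eps}\,t^2 .
\end{align}
Let $\mcal F$ be the set of integral quartic forms $f$ with $\|f\|\ll X$ such that $\varphi$ has a root $\alpha\in[-3,3]$ with $|\varphi'(\alpha)|\ll X\rho$. The implied constants here are taken sufficiently large.

\begin{lemma}\label{lemma:F}
We have $\#\mcal F\ll X^5\rho+X^4t^4$. The number of $f\in\mcal F$ with $f(1,0)\ne0$ is also $O(X^4+X^5\rho^{2/3}\log X)$.
\end{lemma}
\begin{proof}
Put $\rho_1=\max(\rho,t^4/X)$. For $f\in\mcal F$, the polynomial $\varphi/X$ is within $O(\rho_1)$ of a polynomial $(z-\alpha)^2q(z)$, where $\alpha$ and the three coefficients of~$q$ are bounded. So $\mcal F$ is covered by $O(\rho_1^{-4})$ cubes of side $X\rho_1$, and the first bound follows.

Let $c_0,\dots,c_4$ be the coefficients of $f$, with $c_0=f(1,0)\neq0$. The discriminant is a cubic polynomial in $c_4$ with leading coefficient $256c_0^3$, and it is $O(X^6\rho^2)$ as in~\eqref{eq:disc}. This leaves $O(1+X^2\rho^{2/3}/|c_0|)$ values of $c_4$. There are $O(X^3)$ triples $(c_1,c_2,c_3)$, and we sum over $0<|c_0|\ll X$.
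\end{proof}

Suppose that $\rho<X^{-0.51}$. Then Lemma~\ref{lemma:F} and Theorem~\ref{theorem:evertse} give $\#\mcal S\ll X^{4.49}t^2$, where we use the first bound if $t^2\le X^{0.49}$ and the second otherwise. We may therefore assume that
\begin{align}\label{eq:rho}
\rho\ge X^{-0.51},\qquad\text{so that}\qquad |w_1/w_2-\alpha|\ll X^{-0.49}R^{-4}.
\end{align}

\section{An auxiliary polynomial on a segment of forms}\label{section:3}
Here we construct a polynomial which is small near all solutions of a given size on a segment of forms. We need two versions of it, indexed by $r\in\{1,2\}$. Put
\[
\kappa_1=2.485,\qquad\kappa_2=4.5 .
\]

\begin{definition}\label{def:segment}
Let $\kappa\in\{\kappa_1,\kappa_2\}$. A \emph{$\kappa$-segment} consists of a solution in~$\mcal S$, with form $f$ and root~$\alpha$, a non-zero integral quartic form~$g$, and a number $\ell\in[X^{1/200},X]$, such that
\begin{align}\label{eq:segment}
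\ell\|g\|\ll X\rho/\log X,\qquad|\psi(\alpha)|\ll X\rho^2\ell^{-1-\kappa},
\end{align}
where $\psi(z)=g^*(z,1)$. Its \emph{members} are the solutions in $\mcal S$ whose form is $f_\lambda=f+\lambda g$ for an integer $|\lambda|\le\ell$, and whose root is within $\rho/\ell$ of~$\alpha$.
\end{definition}

The form $f$ is irreducible, it represents~$1$, and $\|g\|<\|f\|$. Hence $f$ and $g$ are coprime, and $\psi(\alpha)\ne0$. By Theorem~\ref{theorem:evertse}, each $\lambda$ belongs to $O(1)$ members. We put
\[
\delta=\ell^{-\kappa},\qquad\nu=\ell\psi(\alpha)/\varphi'(\alpha),
\]
so that $|\nu|\ll\rho\delta$. Consider the quartic polynomials
\begin{align}\label{eq:AB}
\begin{split}
A(\tau)&=\frac{\varphi(\alpha+\nu\tau)}{\ell\psi(\alpha)}=\tau+\sum_{j=2}^4O(\delta^{j-1})\tau^j,\\
B(\tau)&=\frac{\psi(\alpha+\nu\tau)}{\psi(\alpha)}=1+\sum_{j=1}^4o(\delta^{j-1})\tau^j .
\end{split}
\end{align}
The estimates for their coefficients follow from \eqref{eq:segment} and $|\varphi'(\alpha)|\asymp X\rho$. With $\lambda=\ell\mu$ and $z=\alpha+\nu\tau$, the equation $\varphi(z)+\lambda\psi(z)=0$ becomes $A(\tau)+\mu B(\tau)=0$.

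\begin{lemma}\label{lemma:branch}
For complex $|\lambda|\le2\ell$, the polynomial $\varphi+\lambda\psi$ has exactly one root $\alpha(\lambda)$ within $\rho/\ell$ of~$\alpha$. It satisfies $|\alpha(\lambda)-\alpha|\le3|\nu|$, and it is real for real~$\lambda$. The derivative of $\varphi+\lambda\psi$ there is $(1+o(1))\varphi'(\alpha)$.
\end{lemma}
\begin{proof}
Apply Rouch\'e's theorem on the circles $|z-\alpha|=\rho/\ell$ and $|\tau|=3$. On each of them $\varphi'(\alpha)(z-\alpha)$ dominates the remaining terms. The last assertion follows from~\eqref{eq:segment}.
\end{proof}

In particular, the root of a member is $\alpha(\lambda)$. Let $\xi=(\xi_0,\dots,\xi_r)$ be variables, which will be specialised to $(m^r,m^{r-1}n,\dots,n^r)$. Let $\xi\mapsto\xi^*$ be the linear map which takes this vector to $(w_1^r,\dots,w_2^r)$. It multiplies $\xi_i$ by $t^{2i-r}$, and in the second chart it also reverses the order. Put $\mathbf v(z)=(z^r,\dots,z,1)$.

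\begin{proposition}\label{prop:aux}
There are absolute constants $k\in\mathbb N$ and $\eta>0$ with the following property. Let $r\in\{1,2\}$, let a $\kappa_r$-segment be given, and let $R_0\ge X^{1/3}$. Then there are an integer $D\asymp\log R_0/\log X$ and a non-zero $P\in\Z[\lambda,\xi]$, of degree at most $D$ in $\lambda$ and homogeneous of degree $k$ in~$\xi$, such that
\[
|P(\lambda,\xi)|\le R_0^{-\eta}
\]
for all complex $\lambda$ and $\xi$ satisfying
\begin{align}\label{eq:tube}
|\lambda|\le2\ell,\qquad\xi^*=s\,\mathbf v(\alpha(\lambda))+\zeta,\qquad|s|\le R_0^{r(1+\eta)},\qquad|\zeta|\le R_0^{r-4}.
\end{align}
\end{proposition}

By \eqref{eq:rho}, every member with $R_0\le R\le R_0^{1+\eta}$ satisfies \eqref{eq:tube}, with $s=w_2^r$.

\begin{proof}
In this proof the constants may depend on $k$, which is fixed at the end. Let $\vartheta$ and $\chi$ be the positive constants in the table below, and put
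\[
\Lambda=\log(1/\delta),\qquad D=\left\lfloor\frac{4k\log R_0}{\vartheta\Lambda}\right\rfloor .
\]
Since $\Lambda\asymp\log X$, the integer $D$ has the stated order, and it tends to infinity with~$k$, uniformly in all the data.

Define $P^*$ by $P^*(\mu,\xi^*)=P(\ell\mu,\xi)$, and let $K=\binom{k+r}{r}$. As $P$ runs over the integral polynomials, the coefficient vector of $P^*$ runs over a lattice of rank $K(D+1)$ and covolume $\ell^{KD(D+1)/2}$. Expand
\[
P^*\bigl(\mu,\,s\mathbf v(z)+(\zeta_0,\dots,\zeta_{r-1},0)\bigr)=\sum_{|J|\le k}p_J(\mu,z)\,s^{k-|J|}\zeta^J ,
\]
where $J$ runs over $K$ multi-indices. In \eqref{eq:tube} we may absorb the last coordinate of $\zeta$ into~$s$. Hence in that region
\begin{align}\label{eq:Pbound}
|P(\lambda,\xi)|\ll R_0^{rk(1+\eta)}\max_J\,R_0^{-4|J|}\,\bigl|p_J(\lambda/\ell,\alpha(\lambda))\bigr| .
\end{align}

Suppose that the coefficients of $P^*$ are real and at most $M$ in absolute value. Write
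\[
B(\tau)^D\,p_J\bigl(-A(\tau)/B(\tau),\,\alpha+\nu\tau\bigr)=\sum_je_{J,j}\tau^j .
\]
This is a polynomial of degree at most $4D+2k$, and the $e_{J,j}$ are real linear forms in the coefficients of~$P^*$. By~\eqref{eq:AB}, the polynomials $A$ and $B$ are $O(1)$ on $|\tau|=1$, and $O(1/\delta)$ on $|\tau|=1/\delta$. On both circles $\alpha+\nu\tau$ is bounded. Cauchy's inequality gives
\begin{align}\label{eq:cauchy}
|e_{J,j}|\le C^DM\delta^{(j-D)^+},
\end{align}
where $y^+=\max(y,0)$. Put $W_J=\vartheta D(\chi-|J|/k)^+$. We wish to have
\begin{align}\label{eq:want}
|e_{J,j}|\le C^DM\delta^{W_J}\qquad\text{for all $J$ and $j$}.
\end{align}
For $j>D+W_J$ this follows from \eqref{eq:cauchy}. For each $j\le D+W_J$, we cut the range of $e_{J,j}$ into $O(\delta^{(j-D)^+-W_J})$ intervals of length $C^DM\delta^{W_J}$. This divides the cube $[0,M]^{K(D+1)}$ into cells, and the logarithm of their number is at most
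\[
\Lambda\sum_J\left((D+1)W_J+\tfrac12W_J^2\right)+O(D).
\]
If some cell has volume larger than the covolume, then two of its points differ by a non-zero lattice vector, by Blichfeldt's principle. So there is a non-zero integral $P$ satisfying \eqref{eq:want}, with
\[
\log M=D\Lambda\left(\frac1{2\kappa_r}+\vartheta m_1+\frac{\vartheta^2m_2}2\right)+O(1),\qquad m_i=\frac1K\sum_J\left(\Bigl(\chi-\frac{|J|}k\Bigr)^+\right)^i .
\]
On $|\tau|\le3$ we have $|B(\tau)|\ge1/2$. Thus \eqref{eq:want} and Lemma~\ref{lemma:branch} give
\[
|p_J(\lambda/\ell,\alpha(\lambda))|\le C^DM\delta^{W_J}\qquad(|\lambda|\le2\ell).
\]
The choice of $D$ gives $R_0^{-4|J|}\le\delta^{\vartheta D|J|/k}$ and $4k\log R_0\le\vartheta(D+1)\Lambda$. Inserting these bounds in \eqref{eq:Pbound}, we obtain
\begin{align}\label{eq:balance}
\frac{\log|P(\lambda,\xi)|}{D\Lambda}\le\frac1{2\kappa_r}-\left[\vartheta\Bigl(\chi-\frac r4-m_1\Bigr)-\frac{\vartheta^2m_2}2\right]+\frac{r\vartheta}4\Bigl(\eta+\frac{1+\eta}D\Bigr)+o(1).
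\end{align}
As $k\to\infty$, the distribution of $|J|/k$ tends to $rz^{r-1}dz$ on $[0,1]$. So $(m_1,m_2)$ tends to $(\chi^2/2,\chi^3/3)$ if $r=1$, and to $(\chi^3/3,\chi^4/6)$ if $r=2$. Our parameters, and the resulting limits, are as follows.
\[
\begin{array}{c|cc|cc|c}
r&\chi&\vartheta&m_1&m_2&\text{bracket in \eqref{eq:balance}}\\ \hline
1&7/12&846/343&49/288&343/5184&2209/10976\\
2&3/4&56/27&9/64&27/512&49/432
\end{array}
\]
We have $2209/10976>0.20125>1/(2\kappa_1)$ and $49/432>1/9=1/(2\kappa_2)$. If $k$ is large and $\eta$ is small, the right side of \eqref{eq:balance} is therefore less than a negative absolute constant. Since $D\Lambda\asymp\log R_0$, the proposition follows on decreasing~$\eta$.
\end{proof}

\section{Solutions of moderate size}\label{section:4}
We now bound the number of members of a segment whose size is at most~$X^L$. Here $L$ is a large absolute constant, which will be fixed in Section~\ref{section:5}. We use the following result of Browning and Heath-Brown \cite[Theorem 1]{BHB}, as stated in \cite[Lemma 6]{CD}.

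\begin{theorem}\label{theorem:bhb}
Let $F\in\Z[X_1,X_2]$ be irreducible of degree $d$, and let $B_1,B_2\ge2$. Let $V$ be the largest value of $B_1^{i}B_2^{j}$ over the monomials $X_1^iX_2^j$ occurring in~$F$. Then the number of integer zeros of $F$ with $|X_1|\le B_1$ and $|X_2|\le B_2$ is
\[
O_{d,\eps}\left(\max(B_1,B_2)^\eps\exp\Bigl(\frac{\log B_1\log B_2}{\log V}\Bigr)\right).
\]
\end{theorem}

Since $f$ and $g$ are coprime, the equations $g=0$ and $f=1$ define a finite subscheme of the affine plane over~$\Q$. We call its closed points the \emph{base points}. Let $e$ be the greatest common divisor of~$4$ and of their degrees. It depends only on the line $f+\Z g$.

\begin{proposition}\label{prop:moderate}
A $\kappa_1$-segment has $O(\ell^{1/e}X^\eps)$ members of size at most~$X^L$. If $g=v^4$, the number is $O(\ell^{1/2}X^\eps)$ even when $e=1$.
\end{proposition}
\begin{proof}
The range $X^{1/3}\le R\le X^L$ is covered by $O(1)$ intervals $[R_0,R_0^{1+\eta}]$. For each of them, Proposition~\ref{prop:aux} with $r=1$ gives a polynomial $P$ of bounded degree. Its value $P(\lambda,m,n)$ at a member is an integer of absolute value less than one, and hence is zero. The surface
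\[
f(u,v)+\lambda g(u,v)=1
\]
is irreducible. The polynomial $P$ does not vanish on it, because $P$ is homogeneous in $(u,v)$ and the projection to $(\lambda,u:v)$ is dominant. So the members lie on $O(1)$ curves of bounded degree on the surface, each irreducible over~$\Q$.

Let $\Gamma$ be one of these curves. If $\lambda$ is constant on $\Gamma$, there are $O(1)$ members on it. Otherwise put $N=[\Q(\Gamma):\Q(\lambda)]$. For some bounded integer $j$, the function $u+jv$ generates this extension. It satisfies an irreducible relation $F(\lambda,u+jv)=0$ of bounded degree, and of degree $N$ in the second variable. We apply Theorem~\ref{theorem:bhb} with $B_1=\ell$ and $B_2=X^{L+1}$. Since $V\ge B_2^N$, the curve contains $O(\ell^{1/N}X^\eps)$ members.

We claim that $e$ divides $N$. If $g$ vanishes on $\Gamma$, then $\Gamma$ is the product of the $\lambda$-line and a base point, and $N$ is the degree of that point. Otherwise $\lambda=(1-f)/g$ on $\Gamma$, so $\Gamma$ is birational to its image in the $(u,v)$-plane. Let $d$ be the degree of the image, and let $w$ be the homogenising coordinate. The forms $w^4-f$ and $g$ cut out divisors of degree $4d$ on the smooth projective model of~$\Gamma$. Then $N$ equals $4d$ minus the degree of their common part. A common zero has $w\neq0$, as $f$ and $g$ are coprime. So the common part is a rational divisor lying over the base points, and its degree is divisible by~$e$. This proves the claim, and the first assertion.

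It remains to treat $g=v^4$ and $N=1$. Then $u$ and $v$ are rational functions of $\lambda$ on~$\Gamma$. We may assume that $v\ne0$, since a solution with $n=0$ has $R\le1$. The functions $u$ and $v$ cannot both be polynomials. Indeed, $f(1,0)\neq0$, so the polynomial $f(u,v)+\lambda v^4$ would have degree $4\deg u$ if $\deg u>\deg v$, and degree $4\deg v+1$ otherwise. Thus one of $u$ and $v$ equals $p/q$, where $p$ and $q$ are coprime polynomials of bounded degree and $q$ is not constant. If the members on $\Gamma$ have more than $\deg p+\deg q$ values of $\lambda$, they determine $(p,q)$ up to a scalar through linear equations. By Cramer's rule, we may then take $p$ and $q$ with integer coefficients of size at most~$X^C$. At a member, $q(\lambda)$ divides $p(\lambda)$, and therefore divides the non-zero integer $\Res(p,q)$. The divisor bound leaves $O(X^\eps)$ values of~$\lambda$.
\end{proof}

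The number $e$ can be read off from the factors of $g$. Let $h$ be a primitive irreducible factor of~$g$, of degree~$d$. If $h\ne\pm v$, let $\beta$ be a root of $h(z,1)$, and put $K_h=\Q(\beta)$ and $f[h]=f(\beta,1)$. If $h=\pm v$, put $K_h=\Q$ and $f[h]=f(1,0)$. The base points on $h=0$ correspond to the irreducible factors of $Z^4-f[h]$ over~$K_h$, and their degrees are $d$ times the degrees of those factors. By Capelli's theorem, this polynomial is irreducible unless $\pm f[h]$ is a square in $K_h$ for some sign. Its factors have even degree unless $f[h]$ is a fourth power. We obtain the following.

\begin{lemma}\label{lemma:types}
Say that $f$ satisfies the condition $(d,j)$ if $g$ has a factor $h$ as above, of degree~$d$, such that $\pm f[h]$ is a $j$-th power in $K_h$ for some sign. Suppose that $f$ satisfies none of $(1,4)$, $(2,4)$ and $(3,2)$. Then $e\ge2$. If $f$ does not satisfy $(1,2)$ either, then $e=4$.
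\end{lemma}

\section{Solutions of very large size}\label{section:5}
When $\log R/\log X$ is large, so is the degree of the auxiliary polynomial, and we need a different argument. This section is devoted to the following estimate.

\begin{proposition}\label{prop:huge}
If the absolute constant $L$ is large enough, a $\kappa_2$-segment has $O(\log X)$ members of size greater than~$X^L$.
\end{proposition}

Since $\log R\ll X^C$, the possible sizes are covered by $O(\log X)$ intervals $[R_0,R_0^{1+\eta}]$ with $R_0\ge X^L$ and $\log R_0\ll X^C$. We fix one interval, and show that it accounts for $O(1)$ members. Let $P$ and $D$ be given by Proposition~\ref{prop:aux} with $r=2$.

We begin by introducing coordinates in which the roots of $f_\lambda$ do not move. Over an algebraic closure $\Omega$ of $\Q(\lambda)$, write $f_\lambda=L_1L_2L_3L_4$ with linear forms~$L_i$. Let $[L_i,L_j]$ denote the determinant of two of them, and put
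\[
\Theta_i=\sum_{j\ne i}[L_i,L_j]\prod_{l\ne i,j}L_l .
\]
These quadratic forms do not depend on the scaling of the $L_i$, and we regard them as linear forms in $\xi=(u^2,uv,v^2)$. Their coefficients are sums of products containing one coefficient of each~$L_l$. By Kronecker's theorem on the factors of a polynomial, they are integral over $\Z[\lambda]$. We have
\begin{align}\label{eq:theta}
\Theta_1+\Theta_2+\Theta_3+\Theta_4=0,\qquad\Theta_1-\Theta_2=4[L_1,L_2]L_3L_4,
\end{align}
and similarly for the other pairs. Let $M=M(\lambda)$ be the linear map $\xi\mapsto(\Theta_1,\dots,\Theta_4)$, with values in the space $\mcal V$ of vectors $\theta$ with sum zero. We use $\theta_1,\theta_2,\theta_3$ as coordinates on $\mcal V$. Put $\Delta(\lambda)=\Disc f_\lambda$. The following properties will be used.

\begin{enumerate}
\item By \eqref{eq:theta}, we have $(\det M)^2=2^8\Delta$. The zero of $L_1$ is mapped to a multiple of $(3,-1,-1,-1)$.
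\item An automorphism of $\Omega$ over $\Q(\lambda)$ takes $M$ to $\sigma M$ for some $\sigma\in S_4$. The automorphisms over $\Qbar(\lambda)$ give a transitive subgroup $\mcal G$ of $S_4$, because $f+\lambda g$ is irreducible over $\Qbar(\lambda)$.
\item At a solution, the four values $\Theta_i(m,n)$ are the roots of $Q(u,1)$, all multiplied by~$4$ or all by~$-4$. By covariance, it is enough to check this for $(Q,1,0)$, where it is immediate.
\item The polynomial $\Delta$ is not constant. Otherwise the map $-f/g$, of degree four, would be a connected unramified cover of the affine line.
\end{enumerate}

Make the same construction for the generic quartic form, with coefficients $c_0,\dots,c_4$. The matrices $M^{-1}\partial M/\partial c_i$ are Galois invariant. So their entries are rational functions over $\Q$, regular where the discriminant is non-zero. It follows that for some absolute integer $j_0\geq1$ the derivation
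\[
\mcal D=\Delta_1\left(\frac\partial{\partial\lambda}-\Bigl(M^{-1}\frac{dM}{d\lambda}\,\xi\Bigr)\cdot\frac\partial{\partial\xi}\right),\qquad\Delta_1=j_0\Delta^{j_0},
\]
preserves $\Z[\lambda,\xi]$. It preserves the degree in $\xi$, raises the degree in $\lambda$ by $O(1)$, and satisfies $\mcal D(M\xi)=0$.

Consider a member, with parameter $\lambda_0$ and vector $\xi^0=(m^2,mn,n^2)$. As $|\Delta(\lambda_0)|\ge1$, we have $|\Delta|\ge1/2$ on a disc $U$ of radius $X^{-C}$ about~$\lambda_0$. By the transitivity of~$\mcal G$, we can embed the splitting field of $f_\lambda$ over $\Qbar(\lambda)$ in the meromorphic functions on~$U$, fixing $\Qbar(\lambda)$, so that $L_1$ corresponds to the root $\alpha(\lambda)$. The entries of $M$ and $M^{-1}$ are then holomorphic on $U$ and bounded by~$X^C$. Put $\theta^0=M(\lambda_0)\xi^0$, and let
\[
\mcal B=\left\{\theta\in\mcal V(\mathbb C)\colon|\theta_1|\le R_0^{2(1+\eta)},\ \ |\theta_i-\theta_j|\le R_0^{-2}\text{ for }i,j\ge2\right\}.
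\]
For a form $\Pi$ on $\mcal V$, write $|\Pi|_{\mcal B}=\sup_{\mcal B}|\Pi|$. On forms of bounded degree this norm is multiplicative up to absolute constants, since $\mcal B$ is a linear image of a fixed convex body. By the first property above, $\theta^0\in X^C\mcal B$, and the vectors in $X^{-C}M(\lambda)^{-1}\mcal B$ satisfy~\eqref{eq:tube}. Hence
\begin{align}\label{eq:PB}
|P\circ M^{-1}|_{\mcal B}\le X^CR_0^{-\eta}\qquad(\lambda\in U).
\end{align}

We call a form in $\Omega[\xi]$ \emph{horizontal} if it is an $\Omega$-multiple of $\Pi(M\xi)$ for some $\Pi\in\Qbar[\theta]$. Factors and Galois conjugates of horizontal forms are horizontal. By Gauss's lemma we can therefore write
\[
P=P_0P_1,\qquad P_0,P_1\in\Z[\lambda][\xi],
\]
where $P_0$ is horizontal and primitive over $\Z[\lambda]$, and $P_1$ has no horizontal factor of positive degree in $\xi$. The next lemma shows that the smallness of $P$ cannot come from~$P_0$.

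\begin{lemma}\label{lemma:horizontal}
We have $|P_0\circ M^{-1}|_{\mcal B}\ge X^{-C}$ for $\lambda\in U$.
\end{lemma}
\begin{proof}
Let $j$ be the degree of $P_0$ in $\xi$, and put
\[
\Pi_0(\theta)=P_0(\lambda,\adj(M)\theta),\qquad\Pi_1(\theta)=\prod_{\sigma\in S_4}\Pi_0(\sigma\theta).
\]
The coefficients of $\Pi_0$ lie in the integral closure $\mcal O$ of $\Z[\lambda]$ in the splitting field of~$f_\lambda$. A Galois automorphism takes $\Pi_0$ to $\pm\Pi_0\circ\sigma^{-1}$. Thus $\Pi_1$ has coefficients in $\Z[\lambda]$. As $P_0$ is horizontal, we have $\Pi_1=q(\lambda)\Pi_2(\theta)$, where $q\in\Z[\lambda]$ and $\Pi_2\in\Z[\theta]$ is primitive and $S_4$-invariant.

We have $\Pi_0(M\xi)=(\det M)^jP_0$, and $P_0$ is primitive. So the content of $\Pi_0$ divides $(\det M)^j$ at every height one prime of $\mcal O$. By Gauss's lemma, $q$ divides $(2^8\Delta)^{12j}$ in $\Z[\lambda]$. The quotient has bounded degree and coefficients of size at most $X^C$. Therefore $|q(\lambda)|\ge X^{-C}$ on~$U$.

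The plane curve $\Pi_2=0$ has degree $24j$, and it has the same multiplicity at the four permutations of $(3:-1:-1:-1)$. By B\'ezout's theorem, applied to a general conic through these points, that multiplicity is at most $12j$. So when $\Pi_2$ is written in the coordinates $\theta_1$, $\theta_2-\theta_3$, $\theta_2-\theta_4$, it contains a monomial of degree at least $12j$ in~$\theta_1$. The coefficients are rational with bounded denominators. It follows that $|\Pi_2|_{\mcal B}\gg1$, and hence $|\Pi_1|_{\mcal B}\ge X^{-C}$.

Since $P_0$ is horizontal, each element of $\mcal G$ multiplies $\Pi_0$ by a root of unity. The stabiliser $S_3$ of the first index preserves $\mcal B$, and $S_4=\mcal G\cdot S_3$. So all $24$ factors of $\Pi_1$ have the same norm, and $|\Pi_0|_{\mcal B}\ge X^{-C}$. Dividing by $(\det M)^j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:huge}]
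By \eqref{eq:PB} and Lemma~\ref{lemma:horizontal}, the holomorphic function
\[
F(\lambda)=P_1\bigl(\lambda,M(\lambda)^{-1}\theta^0\bigr)
\]
is bounded by $X^CR_0^{-\eta}$ on $U$. Write $\partial=\Delta_1\,d/d\lambda$. Then $(\partial^jF)(\lambda_0)=(\mcal D^jP_1)(\lambda_0,\xi^0)$ is an integer. For $j\le D$ we have $j\le X^C$, and Cauchy's inequality on nested discs gives
\[
|(\partial^jF)(\lambda_0)|\le X^{C(j+1)}R_0^{-\eta}.
\]
Recall that $D\asymp\log R_0/\log X\ge L$, and that $\Delta_1(\lambda_0)\ne0$. If $L$ is large, we conclude that $F$ vanishes at $\lambda_0$ to order $\gg D$.

Now write
\[
P_1(\lambda,M^{-1}\theta)=\sum_{i=1}^{N}a_i(\lambda)\Phi_i(\theta),
\]
where the $a_i\in\Omega$ are linearly independent over $\Qbar$, and so are the forms $\Phi_i\in\Qbar[\theta]$. Here $N=O(1)$, and the $\Phi_i$ have no common factor. The $a_i$ are constant linear combinations of the coefficients on the left, so they are holomorphic on~$U$. Their Wronskian $W=\det(\partial^{j}a_i)_{0\le j<N,\,i}$ is not zero, and
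\[
\mcal D^jP_1=\sum_i(\partial^ja_i)\,\Phi_i(M\xi).
\]
So the matrix formed by the coefficients in $\xi$ of $P_1,\mcal DP_1,\dots,\mcal D^{N-1}P_1$ has a non-zero minor of order~$N$. This minor is a polynomial in $\lambda$ of degree $O(D)$, independent of the member. On $U$ it equals $W$ times a holomorphic function.

Suppose that the numbers $\Phi_i(\theta^0)$ are not all zero. Then $F=\sum_i\Phi_i(\theta^0)a_i$ is a non-trivial constant combination of the~$a_i$. Hence the order of $W$ at $\lambda_0$ is at least that of $F$ minus $N$. If $L$ is large, the minor therefore vanishes at $\lambda_0$ to order $\gg D$. This can happen for only $O(1)$ values of~$\lambda_0$.

For the remaining members, $\theta^0$ is a common zero of the $\Phi_i$. There are at most $k^2$ such zeros in the projective plane. Suppose that two members have proportional vectors~$\theta^0$. By the third property above and by \eqref{eq:Q}, their points satisfy $(x',y',a')=(s^2x,s^3y,s^4a)$ for some $s\neq0$. As $xy\ne0$, the number $s$ is rational. Both points are primitive, so $s=\pm1$, and the two members have the same value of~$\Delta$. Since $\Delta$ is a non-constant polynomial of degree at most six, there are $O(1)$ remaining members.
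\end{proof}

\section{Covering the quartic forms by segments}\label{section:6}
We combine the results on single segments to bound the number of large points.

\begin{theorem}\label{theorem:large}
We have $\#\mcal P(X)\ll X^{4.499+\eps}$.
\end{theorem}

The main work is to prove \eqref{eq:goal}. We first explain how a choice of directions $g$ gives a covering. Let $\kappa\in\{\kappa_1,\kappa_2\}$, let $\ell\in[X^{1/200},X]$, and let $0<\omega\ll\rho\ell^{-\kappa}$. Divide $[-2,2]$ into intervals $\mcal I$ of length $\asymp\omega$. Suppose that for each $\mcal I$ we have a non-zero integral form $g=g_{\mcal I}$ with
\begin{align}\label{eq:direction}
\ell\|g\|\ll X\rho/\log X,\qquad|g^*(z,1)|\ll X\rho\,\omega/\ell\quad(z\in\mcal I).
\end{align}
For each $\mcal I$, cut every coset of $\Z g_{\mcal I}$ into \emph{blocks} of $\lfloor\ell\rfloor$ consecutive forms. A solution in $\mcal S$ with root in $\mcal I$ \emph{belongs} to the block for $\mcal I$ which contains its form. A block is \emph{occupied} if some solution belongs to it.

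\begin{lemma}\label{lemma:blocks}
The solutions belonging to an occupied block are members of a single $\kappa$-segment. The forms in an occupied block lie in $\mcal F$. For any set $\mcal E$ of forms, the number of occupied blocks contained in $\mcal E$ is $O(\#\mcal E/\ell)$.
\end{lemma}
\begin{proof}
Take any solution belonging to the block. Then \eqref{eq:direction} implies \eqref{eq:segment}, and $\omega=o(\rho/\ell)$, which gives the first assertion. We also have $|\nu|\ll\omega$. By Lemma~\ref{lemma:branch}, every form in the block lies in $\mcal F$ and has a real root within $O(\omega)$ of~$\mcal I$. A given form has at most four roots, so it lies in $O(1)$ occupied blocks.
\end{proof}

Our main source of directions is Minkowski's theorem on linear forms. Let $0.52\le\sigma<1$ be a constant with $\sigma\kappa\le5(1-\sigma)$, and put
\begin{align}\label{eq:minkowski}
G=X^{1-\sigma},\qquad\ell=\rho X^\sigma/\log X,\qquad\omega=G^{-5}.
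\end{align}
Then $\ell\ge X^{1/200}$ by \eqref{eq:rho}, and $\omega\le X^{-\sigma\kappa}\ll\rho\ell^{-\kappa}$. For each $\mcal I$, Minkowski's theorem gives a non-zero integral $g$ such that the four non-constant coefficients of $g^*(z,1)$ are at most~$G$, and its value at a point of $\mcal I$ is at most~$G^{-4}$. Thus
\begin{align}\label{eq:g}
\|g\|\ll G,\qquad|g^*(z,1)|\ll G^{-4}\quad(z\in\mcal I),
\end{align}
and \eqref{eq:direction} holds. If $f$ is the form of a solution with root $\alpha\in\mcal I$, then removing the factor $u-\alpha v$ from $f^*$ shows that
\begin{align}\label{eq:res}
0<|\Res(f,g)|\ll G^{-4}\cdot X^4G^3=X^4/G .
\end{align}
The next lemma counts the forms which satisfy the conditions of Lemma~\ref{lemma:types}.

\begin{lemma}\label{lemma:special}
Let $t<X^{1/9}$ and $G=X^{0.332}$. Let $\mcal E_{d,j}$ be the set of integral quartic forms $f$ with $\|f\|\ll X$ for which there is a primitive irreducible form $h$ of degree~$d$ such that
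\[
\|h\|\ll Gt^{4-d},\qquad0<|\Res(f,h)|\ll X^4/G,\qquad\pm f[h]\in(K_h^\times)^j .
\]
Then
\[
\#\mcal E_{1,2}\ll X^{4.5+\eps}t^2,\qquad\#\mcal E_{1,4}+\#\mcal E_{2,4}+\#\mcal E_{3,2}\ll X^{4.498+\eps}t^2 .
\]
\end{lemma}
\begin{proof}
If $h=\pm v$, there are $O((X/t^4)^{1/j})$ choices for $f(1,0)$ and $O(X^4t^4)$ for the other coefficients. This gives $O(X^{4.5}t^2)$ forms for $j=2$ and $O(X^{4.25}t^3)$ for $j=4$, as required.

Otherwise $h_0=h(1,0)\ne0$. Suppose that $\|h\|\asymp Z$, where $Z$ is a power of two with $t^d\ll Z\ll Gt^{4-d}$. There are $O(Z^{d+1})$ such~$h$. Fix one of them. Two forms with the same value $f[h]$ differ by $hh'$, where $h'$ is integral and $\|h'\|\ll X/Z$. Since $t^6<X/G$, we have $X/Z\gg t^{4-d}$. So each value $f[h]$ arises from $O((X/Z)^{5-d})$ forms.

We count the values. The resultant $\Res(f,h)=\pm h_0^4\,\mathrm N(f[h])$ is $O(Y)$, where $Y=\min(X^dZ^4,X^4/G)$ and $\mathrm N$ denotes the norm from $K_h$. The fractional ideal $\mathfrak a=(1,\beta)$ has norm $1/|h_0|$, and $f[h]\in\mathfrak a^4$. Write $f[h]=\pm\gamma^j$. Then $\gamma\in\mathfrak a^{4/j}$, so two distinct values of $\gamma$ satisfy $|\mathrm N(\gamma-\gamma')|\ge|h_0|^{-4/j}$. The conjugates of $\gamma$ have absolute values between $X^{-C}$ and $X^C$. We restrict each absolute value to a dyadic interval, which can be done in $O(\log^3X)$ ways. Then $\gamma$ lies in a box of volume $O((Y/h_0^4)^{1/j})$ in $K_h\otimes\R$. This box can be cut into $O(Y^{1/j})$ smaller ones, each containing at most one~$\gamma$.

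The contribution of $Z$ is thus $O(X^{5-d+\eps}Z^{2d-4}Y^{1/j})$. For $d=1$ this is $O(X^{4+1/j+\eps})$. For $(d,j)=(2,4)$ it is $O(X^{3.5+\eps}Gt^2)$. For $(d,j)=(3,2)$ it is $O(X^{4+\eps}G^{3/2}t^2)$, and $G^{3/2}=X^{0.498}$. Summing over $Z$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:large}]
We prove \eqref{eq:goal} under the assumption \eqref{eq:rho}, in three cases. Note that $X^4t^4\ll X^{4.5}t^2$, since $t^4\ll X$.

\medskip
\emph{Solutions with $R>X^L$.} We use \eqref{eq:minkowski} with $\kappa=\kappa_2$ and $\sigma=0.52$, for which $\sigma\kappa=2.34<2.4$. By Proposition~\ref{prop:huge} and Lemmas~\ref{lemma:F} and~\ref{lemma:blocks}, the number of these solutions is
\[
\ll(X^5\rho+X^{4.5}t^2)\,\ell^{-1}\log X\ll X^{4.495+\eps}t^2 .
\]

\emph{Solutions with $R\le X^L$, when $t\ge X^{1/9}$.} We take $\kappa=\kappa_1$ and
\[
g_{\mcal I}=v^4,\qquad\ell=(Xt^4\rho^2)^{2/7},\qquad\omega=\rho\ell^{-5/2}.
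\]
Then $X^{0.12}\le\ell\le X$ and $\|v^4\|=t^{-4}=X\rho\,\omega/\ell$, so \eqref{eq:direction} holds. The coefficient $f(1,0)$ is constant on a block. There are $O(X^{4.5}t^2)$ forms for which $|f(1,0)|$ is a non-zero square. By the second assertion of Proposition~\ref{prop:moderate}, their blocks contribute $O(X^{4.5+\eps}t^2\ell^{-1/2})$, which is sufficient. The other blocks have $e=4$ by Lemma~\ref{lemma:types}. They contribute
\[
\ll(X^5\rho+X^{4.5}t^2)\,\ell^{-3/4}X^\eps\ll X^{5-3/14+\eps}t^{-6/7}+X^{4.41+\eps}t^2 .
\]
The first term is $O(X^{4.47}t^2)$, because $t^{20/7}\ge X^{20/63}$.

\medskip
\emph{Solutions with $R\le X^L$, when $t<X^{1/9}$.} We use \eqref{eq:minkowski} with $\kappa=\kappa_1$ and $\sigma=0.668$. This is allowed, since $\sigma\kappa=1.65998<1.66$. Here $\ell\ge X^{0.15}$.

Consider an occupied block which satisfies the condition $(d,j)$ of Lemma~\ref{lemma:types}, for a factor $h$ of~$g$. The cofactor $g/h$ has norm at least $t^{d-4}$, so $\|h\|\ll Gt^{4-d}$. The quantities $f[h]$ and $\Res(f,h)$ are constant on the block, and the latter divides the resultant in~\eqref{eq:res}. Hence the block is contained in $\mcal E_{d,j}$.

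By Lemma~\ref{lemma:special} and Theorem~\ref{theorem:evertse}, the blocks satisfying $(1,4)$, $(2,4)$ or $(3,2)$ contribute $O(X^{4.498+\eps}t^2)$. The remaining blocks which satisfy $(1,2)$ have $e\ge2$. By Proposition~\ref{prop:moderate} and Lemma~\ref{lemma:blocks}, they contribute $O(X^{4.5+\eps}t^2\ell^{-1/2})$. All other blocks have $e=4$, and they contribute
\[
\ll(X^5\rho+X^{4.5}t^2)\,\ell^{-3/4}X^\eps\ll X^{4.499+\eps}t^2,
\]
since $\frac34\cdot0.668=0.501$. This completes the proof of \eqref{eq:goal}.

\medskip
By Lemma~\ref{lemma:reduction}, the number of primitive points in $\mcal P(X)$ is at most the sum of $t^{-2}\#\mcal S$ over the $O(\log^2X)$ classes. It is therefore $O(X^{4.499+\eps})$. By Theorem~\ref{theorem:baker}, this bound holds for all $X\ge1$. Every point of $\mcal P(X)$ has the form $(s^4a,s^6b,s^2x,s^3y)$, where $s\le X^{1/2}$ is a positive integer and $(a,b,x,y)$ is a primitive point of $\mcal P(X/s^2)$. Summing over $s$ proves the theorem.
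\end{proof}

\section{The average number of integral points on elliptic curves}\label{section:7}
It remains to count the small points. Put $X=T^{1/6}$ and
\[
A_0=2^{-4}3^{-4/3}X^2,\qquad B_0=2^{-7}3^{-6}X^3 .
\]
The condition $H(Y_{a,b})<T$ means that $|a|<A_0$ and $|b|<B_0$. There are $O(X)$ singular pairs in this range. So the number of curves of height less than $T$ is
\begin{align}\label{eq:curves}
4A_0B_0+O(X^3)=2^{-9}3^{-22/3}T^{5/6}+O(T^{1/2}).
\end{align}

\begin{theorem}\label{theorem:main}
Let $c$ be the constant \eqref{eq:c}. Then $0<c<\infty$, and for every $\eps>0$ we have
\[
N(T)=c\,T^{3/4}+O_\eps\left(T^{3/4-1/6000+\eps}\right).
\]
The average number of integral points on the curves $Y_{a,b}$ of height less than~$T$, counted modulo $(x,y)\mapsto(x,-y)$, is
\[
2^93^{22/3}\,c\;T^{-1/12}\left(1+O_\eps\bigl(T^{-1/6000+\eps}\bigr)\right).
\]
\end{theorem}
\begin{proof}
The number $N(T)$ counts the integer triples $(x,y,a)$ in the region
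\begin{align}\label{eq:region}
y\ge0,\qquad|a|<A_0,\qquad|y^2-x^3-ax|<B_0
\end{align}
for which the corresponding curve is non-singular. In this region $x\ge-CX$. For fixed $x$ and $a$, the values of $y$ form an interval of length
\[
l(x,a)=\sqrt{(x^3+ax+B_0)^+}-\sqrt{(x^3+ax-B_0)^+}.
\]
We have $l\ll X^{3/2}$ always, and $l\ll X^3x^{-3/2}$ for $x\ge CX$. So the region has finite volume, and the part with $x>X^2$ has volume $O(X^4)$. Replacing $y$ by the variable $b=y^2-x^3-ax$ and rescaling, we find that the volume is $cX^{9/2}$.

Consider first $x\le X^2$. There are $O(X^4)$ pairs $(x,a)$, and each has $l(x,a)+O(1)$ values of~$y$. In each variable separately, $l$ is monotone on each of $O(1)$ intervals. Replacing the sums over $x$ and $a$ by integrals therefore causes an error $O(X^{7/2})$. The singular curves contribute $O(X^3)$. Thus the points with $x\le X^2$ number $cX^{9/2}+O(X^4)$.

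Next let $x\ge CX$. Then $y$ lies in an interval of length $O(X^2x^{-1/2})$. Given $y$, the coefficient $a$ lies in an interval of length $O(X^3/x)$. Hence for $x_0\ge CX$ the number of points with $x_0<x\le C_0X^4$ is
\begin{align}\label{eq:tail}
\ll\sum_{x_0<x\le C_0X^4}\left(X^2x^{-1/2}+1\right)\left(X^3x^{-1}+1\right)\ll X^5x_0^{-1/2}+X^4 .
\end{align}
For $x_0=X^2$ this is $O(X^4)$. The points with $x>C_0X^4$ lie in $\mcal P(X)$, so Theorem~\ref{theorem:large} gives
\[
N(T)=cX^{9/2}+O(X^{4.499+\eps}).
\]
This is the first formula, and the second follows from \eqref{eq:curves}.
\end{proof}

\begin{corollary}
The number of curves $Y_{a,b}$ of height less than $T$ which have an integral point is $cT^{3/4}+O_\eps(T^{3/4-1/6000+\eps})$. All but $O_\eps(T^{3/4-1/6000+\eps})$ of them have exactly one integral point, up to the sign of~$y$.
\end{corollary}
\begin{proof}
Take $x_0=X^{1.1}$. By \eqref{eq:tail} and Theorem~\ref{theorem:large}, there are $O(X^{4.499+\eps})$ points with $x>x_0$. Consider two points $(x_1,y_1)$ and $(x_2,y_2)$ on the same curve, with $x_1\ne x_2$ and $x_1,x_2\le x_0$. They determine the curve. We have $|y_i|\ll x_0^{3/2}$, and $x_1-x_2$ divides $y_1^2-y_2^2$. By the divisor bound there are $O(x_0^{4+\eps})$ such pairs with $y_1^2\ne y_2^2$. There are $O(x_0^{7/2})$ with $y_1^2=y_2^2$. So the curves with at least two points carry $O(X^{4.499+\eps})$ points in all, and the corollary follows from Theorem~\ref{theorem:main}.
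\end{proof}

\end{document}
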